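\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\bar}[1]{\overline{#1}}
\DeclareMathOperator{\den}{den}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
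\numberwithin{equation}{section}

\begin{document}

\title{Nearly optimal bounds for the pyjama problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cN(\eps)$ be the least number of rotations about the origin of the ``pyjama stripe'' $\{(x,y) : \operatorname{dist}(x,\Z)<\eps\}$ that cover the plane. We prove that, for small $\eps$,
\[
c\,\eps^{-1}(\log\log \eps^{-1})^{1/7}\le \cN(\eps)\le \eps^{-1}(\log \eps^{-1})^{C}.
\]
The best previous upper bound was quasipolynomial in $\eps^{-1}$, and the best previous lower bound was linear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\eps>0$, and write $\|x\|$ for the distance from $x$ to the nearest integer. By a \emph{rotation} we mean a complex number $\theta$ of modulus one. It determines a pyjama stripe
\[
E_\theta:=\{z\in\C \,:\, \|\Re(\theta z)\|<\eps\},
\]
and we say that a set $\Theta$ of rotations \emph{covers} $z$ if $z\in E_\theta$ for some $\theta\in\Theta$. Iosevich, Kolountzakis and Matolcsi \cite{ikm} asked whether some finite set covers all of $\C$. After partial results of Malikiosis, Matolcsi and Ruzsa \cite{mmr}, Manners \cite{manners} proved that one does, for every $\eps$. His argument gives no bound on the size of the set.

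\begin{problem}[{Quantitative pyjama problem; \cite[Problem 41]{green}}]
What is the least size $\cN(\eps)$ of a set of rotations covering $\C$? In particular, is $\cN(\eps)\le\eps^{-O(1)}$?
\end{problem}

Kravitz and Leng \cite{kl} showed that $\cN(\eps)\le\exp\exp\exp(\eps^{-O(1)})$. Recently Li \cite{li} proved that
\[
\left(\tfrac{\pi}{2}+\tfrac1{300}\right)\eps^{-1}\le\cN(\eps)\le\exp\left((\log\eps^{-1})^{50000}\right)
\]
for small $\eps$, and proposed the problem of showing that $\eps\,\cN(\eps)\to\infty$.

We prove a polynomial upper bound with the optimal exponent, $\cN(\eps)=\eps^{-1+o(1)}$, and we also prove that $\eps\,\cN(\eps)\to\infty$. The upper bound retains the two-stage plan of \cite{manners}, but both stages need new arguments. We use no dynamics or entropy theory, and we do not need the zero-free strips for Hecke $L$-functions on which \cite{li} relies.

\section{Overview of the proof}

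\subsection{Statement}

\begin{thm}\label{upper}
There is an absolute constant $C$ such that, for all sufficiently small $\eps$, some set of at most $\eps^{-1}(\log\eps^{-1})^C$ rotations covers $\C$.
\end{thm}

\begin{thm}\label{lower}
There is an absolute constant $c>0$ such that, for all sufficiently small $\eps$, no set of at most $c\,\eps^{-1}(\log\log\eps^{-1})^{1/7}$ rotations covers $\C$.
\end{thm}

\begin{remark}\hspace{0pt}
\begin{enumerate}[label=(\roman*)]
\item We do not determine the exact order of $\eps\,\cN(\eps)$. A heuristic of Manners, reported in \cite{kl}, suggests an upper bound of order $\log\eps^{-1}\log\log\eps^{-1}$. Our $C$ is large, and we have not tried to reduce it.
\item The rotations in Theorem \ref{upper} are algebraic numbers, but they are found by random choices and are not explicit.
\end{enumerate}
\end{remark}

\subsection{The rationality lemma}

Rotations in $\Q(i)$ cannot cover the plane \cite{mmr}. The first stage in \cite{manners} is a ``rationality lemma'', which says that they can cover everything except the points near rationals of small denominator, on the scale of the period lattice.

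We prove such a lemma by constructing a probability measure on rotations whose Fourier transform is small away from those points. Its support may be quasipolynomially large. What matters is that the \emph{logarithm} of its common denominator is polylogarithmic in $\eps^{-1}$, since a random sample of nearly linear size then covers as well as the whole support does.

The main step is a nearly sharp bound for a high moment of the Fourier transform. We prove it one prime at a time, in the manner of Chang \cite{chang1}. A pigeonhole argument then locates the large values. A pigeonhole step of this kind occurs in \cite{kl}. The use of a growing number of primes, and of a separate set of low height for the pigeonholing, occurs in \cite{li}.

\subsection{Rational obstructions}

The second stage in \cite{manners} is an ``irrational trick'', which originates in \cite{mmr}. It uses a triangle with sides $n,n,1$ to multiply the remaining rationals by a common multiple $n$ of all possible denominators. Its cost is proportional to $\log n$, which is too much for us, so we use it only to remove a short list of primes.

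To handle the other primes we use rotations in cyclotomic fields of polylogarithmic degree. The unit circle modulo $p$ in such a field is well distributed unless $p$ has small residue degree. We work with a family of fields, and show that for each point of the plane at least one of them is free of this difficulty.

\subsection{The lower bound}

If there are not many more than $\eps^{-1}$ stripes, then the number containing a random point behaves like a Poisson variable, and so is sometimes zero. To prove this we show that unit complex numbers satisfy few short linear relations with integer coefficients of size up to about $\eps^{-1}$. The arithmetic input is a version of Chang's divisor bound for generalized progressions \cite{chang2}, with explicit dependence on the rank.

\subsection{Layout of the paper}

In Section \ref{sec-trick} we state the rationality lemma and a ``cyclotomic lemma'', and combine them to get Theorem \ref{upper}. These lemmas are proved in Sections \ref{sec-rat} and \ref{sec-cyc}. Section \ref{sec-lower}, which is independent of the earlier ones, proves Theorem \ref{lower}. Two technical proofs are postponed to Appendix \ref{app}.

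\subsection{Notation}

Throughout, $\eps$ is sufficiently small, $L=\log\eps^{-1}$, and all implied constants are absolute. We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. For $\rho\in\Q(i)$, $\den(\rho)$ is the least positive integer $q$ with $q\rho\in\Z[i]$.

\section{The irrational trick}\label{sec-trick}

Our version of the rationality lemma is as follows.

\begin{lemma}[Rationality lemma]\label{rat}
There is an integer $Q$ with $\eps^{-1}\le Q\le\exp(L^{O(1)})$ and the following property. For every $R\ge3$ there are $D\in\Z[i]$ with $|D|\ge R$, and a set $\Theta$ of at most $\eps^{-1}L^{O(1)}\log R$ rotations, such that every $z$ not covered by $\Theta$ has the form
\[
z=D\rho+w,\qquad \rho\in\Q(i),\quad \den(\rho)\le Q,\quad |w|\le Q .
\]
\end{lemma}

Fix this $Q$. Put $s=24$ and $X=(\log Q)^3$, and let $\cM$ be the set of primes in $(X,2X]$. Write $\zeta_m=e(1/m)$. For $S\subseteq\cM$ let $K_S$ be the cyclotomic field generated by $i$ and the $\zeta_m$ with $m\in S$. Its ring of integers $\cO_S$ has the $\Z[i]$-basis
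\[
B_S=\Big\{\prod_{m\in S}\zeta_m^{a_m}\,:\,0\le a_m\le m-2\Big\}.
\]
There are $L^{O(1)}$ sets $S$ of size $s$, and each has $|B_S|\le L^{O(1)}$.

\begin{definition}
Let $\tau:\cO_S\to\T$ be an additive homomorphism of finite order. A prime $p$ is \emph{thin} for $\tau$ if some integer multiple of $\tau$ has order exactly $p$ and vanishes on an ideal of index at most $p^s$.
\end{definition}

\begin{lemma}[Cyclotomic lemma]\label{cyc}
Let $S\subseteq\cM$ have size $s$. There are a positive multiple $n_S\le\exp(L^{O(1)})$ of $\lceil 2X\rceil!$, and a set $\Theta_S$ of at most $\eps^{-1}L^{O(1)}$ rotations, with the following property. Suppose that $z\in\C$, and that $\lambda:K_S\to\Q(i)$ is a $\Q(i)$-linear map such that
\begin{enumerate}[label=(\roman*)]
\item $|\zeta z-\lambda(\zeta)|\le Q$ for all $\zeta\in B_S$;
\item $q\lambda(\cO_S)\subseteq n_S\Z[i]$ for some positive integer $q\le Q^{|B_S|}$ coprime to $n_S$;
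\item the homomorphism $\tau=\Re\lambda \pmod 1$ on $\cO_S$ has no thin primes.
\end{enumerate}
Then $\Theta_S$ covers $z$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{upper} given Lemmas \ref{rat} and \ref{cyc}]
Let $S$ range over the $s$-element subsets of $\cM$. Put
\[
n_0=\prod_S n_S,\qquad J=\lceil2\log_2Q\rceil,\qquad n=n_0^{J+1}.
\]
Let $\alpha_0=1$, and let $\alpha_1,\alpha_2$ be the two rotations with real part $1/(2n)$, so that $\alpha_0=n(\alpha_1+\alpha_2)$. Take $D$ and $\Theta$ from Lemma \ref{rat} with $R=4nQ^4$. Since $\log R\le L^{O(1)}$, the set
\[
\Theta'=\bigcup_S\big(\Theta_S\cup\{\alpha_0,\alpha_1,\alpha_2\}\cdot B_S\cdot\Theta\big)
\]
has size at most $\eps^{-1}L^{O(1)}$. Suppose that it does not cover $z$.

For each $\zeta\in\bigcup_SB_S$ and $j\in\{0,1,2\}$, the point $\alpha_j\zeta z$ is not covered by $\Theta$. It is therefore within $Q$ of a point $D\rho_j(\zeta)$ with $\den(\rho_j(\zeta))\le Q$. The number $\rho_0(\zeta)-n\rho_1(\zeta)-n\rho_2(\zeta)$ has denominator at most $Q^3$ and modulus at most $(2n+1)Q/|D|<Q^{-3}$, so it is zero. That is,
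\[
\rho_0(\zeta)/n_0=n_0^J\big(\rho_1(\zeta)+\rho_2(\zeta)\big).
\]
No prime divides $\den(\rho_1(\zeta)+\rho_2(\zeta))\le Q^2$ more than $J$ times. Hence $q(\zeta):=\den(\rho_0(\zeta)/n_0)$ is coprime to $n_0$, and consequently $q(\zeta)=\den(\rho_0(\zeta))\le Q$.

For each $S$, define $\lambda$ on $K_S$ by setting $\lambda(\zeta)=D\rho_0(\zeta)$ for $\zeta\in B_S$. Conditions (i) and (ii) of Lemma \ref{cyc} hold, with $q=\prod_{\zeta\in B_S}q(\zeta)$. As $\Theta_S$ does not cover $z$, there must be a thin prime for every $S$. We show by counting that this is impossible.

Suppose that $p$ is thin for $S$, so that some $t\tau$ has order $p$ and vanishes on an ideal $I$ of index at most $p^s$. We may assume $p\in I$. Then $\cO_S/I$ is a non-zero $\F_p$-algebra of dimension at most $s$. Start from the image of $\Z[i]$ and adjoin the $s$ elements $\zeta_m$ one at a time. The dimension cannot increase at every step. So there is $m\in S$ such that the algebra is generated by $i$ and the $\zeta_{m'}$ with $m'\in S':=S\setminus\{m\}$.

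The algebra is then spanned over $\Z[i]$ by those monomials $\zeta\in B_{S'}$ whose exponents are all less than $s$. Since $t\tau$ vanishes on $\Z[i]\zeta$ whenever $p\nmid q(\zeta)$, we have $p\mid q(\zeta)$ for one of these monomials. In particular $2X<p\le Q$, and $S'$ determines $p$ up to $s^s\log_2Q$ possibilities.

Moreover, $\cO_S/I$ has a residue field $\F_{p^f}$ with $f\le s$. In this field $\zeta_m$ has order $m$, because $p\ne m$. Thus $m\mid\prod_{f\le s}(p^f-1)$, and $p$ determines $m$ up to $s^2\log_2Q$ possibilities. It follows that
\[
\binom{|\cM|}{s}\ll(\log Q)^2\binom{|\cM|}{s-1},
\]
which contradicts $|\cM|\gg(\log Q)^3/\log\log Q$.
\end{proof}

\section{Proof of the rationality lemma}\label{sec-rat}

\subsection{Sampling}

We pass from measures to small sets by a standard random argument.

\begin{lemma}\label{sample}
Let $\omega_1,\dots,\omega_r\in\C$, and let $\mu$ be a probability measure on rotations of the form $\sum_jc_j\omega_j$ with integers $|c_j|\le A$. Then some set of $O(\eps^{-1}r\log(rA/\eps))$ rotations covers every $z$ for which
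\begin{equation}\label{frac}
\mu\{\theta\,:\,\|\Re(\theta z)\|<\eps/2\}\ge\eps/100 .
\end{equation}
\end{lemma}

\begin{proof}
Cut $\T^r$ into $\lceil2rA/\eps\rceil^r$ equal cubes. Classify the points satisfying \eqref{frac} by the cube containing $(\Re(\omega_jz))_j$, and pick a representative of each class. Sample $T$ rotations independently from $\mu$. For a given representative $z$, the probability that none has $\|\Re(\theta z)\|<\eps/2$ is at most $e^{-\eps T/100}$. So for $T$ of the stated size, some sample succeeds for all representatives. Within a class, $\Re(\theta z)$ varies by at most $\eps/2$ modulo $1$.
\end{proof}

\subsection{The moment estimate}

Put $\eta=1/1000$. A \emph{trigonometric polynomial} is here a finite sum $\sum_\xi c_\xi e(\Re(\xi z))$ with frequencies $\xi\in\Q(i)$. It is doubly periodic, and $\|\cdot\|_\kappa$ denotes its $L^\kappa$ norm for the uniform probability measure on a period torus. Given $N$, define the weights
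\[
w_0=1-\eta,\qquad w_1=\dots=w_N=\eta/N .
\]
A congruence modulo a Gaussian prime $\pi$ between elements of $\Q(i)$ includes the assertion that they are $\pi$-integral.

\begin{lemma}\label{oneprime}
Let $\pi$ be a Gaussian prime of prime norm $p\ge4^{1/\eta}$, let $N\ge1/\eta$, and let $\kappa\ge5\eta^{-1}N\log p$. For $0\le n\le N$ and $1\le r<p$, let $f_{n,r}$ be a trigonometric polynomial all of whose frequencies satisfy $\pi^n\xi\equiv r\pmod\pi$. Put
\[
f_n=\frac1{p-1}\sum_rf_{n,r},\qquad f=\sum_nw_nf_n .
\]
Then $\|f\|_\kappa^\kappa\le p^{-(1-4\eta)N}\max_{n,r}\|f_{n,r}\|_\kappa^\kappa$.
\end{lemma}

\begin{proof}
Choose $G\in\Z[i]$ coprime to $\pi$ such that $G\pi^N\xi\in\Z[i]$ for all the frequencies. Fix $z_0\in\C$ and consider the random point
\[
z=z_0+G\sum_{n=1}^Ny_n\pi^{n-1},
\]
where the digits $y_n\in\{0,\dots,p-1\}$ are independent and uniform.

If $\xi$ is a frequency of $f_{n,r}$, then $G\pi^n\xi\in Gr+\pi\Z[i]$. Hence $f_{0,r}(z)$ does not depend on the digits, while for $n\ge1$ we have
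\[
f_{n,r}(z)=g_{n,r}(y_1,\dots,y_{n-1})\,e(bry_n/p)
\]
for some function $g_{n,r}$. Here $b=\Re(G\bar\pi)$, and $p\nmid b$ because $2b\equiv G\bar\pi\pmod\pi$.

Let $\Sigma(z_0)=\sum_{n,r}\E|f_{n,r}(z)|^\kappa$. We claim that
\begin{equation}\label{fibre}
\E|f(z)|^\kappa\le(2p^{2\eta-1})^N\,\Sigma(z_0).
\end{equation}
By homogeneity we may assume $\Sigma(z_0)=1$. Then $|f_0(z)|\le1$. Also $|g_{n,r}|\le\beta:=p^{N/\kappa}$ everywhere, since each string of digits has probability $p^{-N}$. For $n\ge1$ and fixed $y_1,\dots,y_{n-1}$, Parseval's identity gives
\[
\sum_{y_n}|f_n(z)|^2\le\frac p{p-1}\,\beta^2<2\,(4\beta/5)^2 .
\]
So $|f_n(z)|\le4\beta/5$ for all but at most one value of $y_n$, and $|f_n(z)|\le\beta$ for that value.

Put $\nu=\kappa\eta/N\ge5\log p$. As $\beta-1\le2N(\log p)/\kappa$, we have $\nu(\beta-1)\le2\eta\log p$. Therefore
\[
\E_{y_n}\exp\big(\nu(|f_n(z)|-1)\big)\le e^{\nu(\beta-1)}\big(p^{-1}+e^{-\nu/5}\big)\le2p^{2\eta-1}.
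\]
On the other hand, the inequality $t\le e^{t-1}$ and the bound $|f_0(z)|\le1$ give
\[
|f(z)|^\kappa\le\prod_{n=1}^N\exp\big(\nu(|f_n(z)|-1)\big).
\]
Averaging over $y_N,\dots,y_1$ in that order proves \eqref{fibre}.

Finally, average \eqref{fibre} over $z_0$. The sum $\Sigma$ has at most $(N+1)p$ terms, and $(N+1)p\,2^N\le p\,4^N\le p^{2\eta N}$.
\end{proof}

The point of the lemma is that it can be applied to many primes in succession with the same $\kappa$. Let $x=\lceil L^2\rceil$, and let $p_j=\pi_j\bar{\pi_j}$ $(1\le j\le k)$ be the primes in $(x,2x]$ congruent to $1$ modulo $4$. Their product $P$ satisfies $\log P\asymp x$. Set
\[
N=x^3,\qquad M=P^N,\qquad\kappa=5\eta^{-1}N\log(2x),\qquad\delta=\eps^2 .
\]
Note that $\log M\asymp NL^2\asymp L^8$, whereas $\kappa\log(2/\delta)\ll NL\log L$. In particular
\begin{equation}\label{cheap}
(2/\delta)^\kappa\le M^\eta .
\end{equation}

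\begin{proposition}\label{large}
There are $D_0\in\Z[i]$ with $M\le|D_0|^2\le M^{1+\eta}$, and a random rotation $u\in D_0^{-1}\Z[i]$, such that $F(z)=\E\,e(\Re(uz))$ has the following property. The set $\{|F|>\delta\}\subseteq\C/D_0\Z[i]$ is contained in at most $M^{7\eta}$ discs of radius $1/2$.
\end{proposition}

\begin{proof}
For each $j$ and each $1\le r<p_j$, choose $a_{j,r}\in\Z[i]$ with
\[
a_{j,r}\equiv r\pmod{\pi_j},\qquad a_{j,r}\equiv1\pmod{P/\pi_j},\qquad|a_{j,r}|\le P .
\]
The rotation $a_{j,r}/\bar{a_{j,r}}$ is congruent to $r$ modulo $\pi_j$, and to $1$ modulo $\pi_l$ for $l\ne j$. Put $D_0=\prod_j\pi_j^N\prod_{j,r}\bar{a_{j,r}}$. There are at most $2x^2$ pairs $(j,r)$, so $M\le|D_0|^2\le MP^{4x^2}\le M^{1+\eta}$.

Given $0\le n_j\le N$ and $1\le r_j<p_j$ for all $j$, there are unique $r_j'$ such that the rotation
\[
u=\prod_j\big(\bar{\pi_j}/\pi_j\big)^{n_j}\prod_j a_{j,r'_j}/\bar{a_{j,r'_j}}\ \in D_0^{-1}\Z[i]
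\]
satisfies $\pi_j^{n_j}u\equiv r_j\pmod{\pi_j}$ for every $j$. Choose all the $n_j$ and $r_j$ independently, the former according to the weights $w_n$ and the latter uniformly.

Fix $(n_l,r_l)$ for $l>j$, and average $e(\Re(uz))$ over the other variables. By induction on $j$, using Lemma \ref{oneprime} at $\pi_j$, the resulting polynomial has $\kappa$-th moment at most $(p_1\cdots p_j)^{-(1-4\eta)N}$. The case $j=k$ is $\|F\|_\kappa^\kappa\le M^{-1+4\eta}$. By \eqref{cheap}, the set $\{|F|>\delta/2\}$ has area at most $M^{6\eta}$ in $\C/D_0\Z[i]$.

Take a maximal $(\delta/20)$-separated subset of $\{|F|>\delta\}$. The open discs of radius $\delta/40$ about its points are disjoint. They lie in $\{|F|>\delta/2\}$, because $|\nabla F|\le 7$. So the subset has $O(\delta^{-2}M^{6\eta})\le M^{7\eta}$ points, and these serve as the centres.
\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Lemma \ref{rat}]
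Let $\ell$ be the least integer with $\ell^\ell\ge M^{8\eta}$. Then $\ell\le L^{O(1)}$ and $\ell^\ell\le M^{9\eta}$. The first $\ell^2$ primes congruent to $1$ modulo $4$ are at most $\ell^3$; choose a Gaussian prime above each. Let $V$ be the set of rotations $\bar a/a$, where $a$ is a product of $\ell$ distinct chosen primes. Then
\[
|V|=\binom{\ell^2}{\ell}\ge M^{8\eta},\qquad|a|^2\le M^{27\eta}.
\]
Let $\mu$ be the law of $uv$, where $u$ is as in Proposition \ref{large} and $v\in V$ is uniform and independent of $u$. Its Fourier transform is $\widehat\mu(z)=\E_vF(vz)$.

Suppose that $|\widehat\mu(z)|>2\delta$. Then $|F(vz)|>\delta$ for more than $\delta|V|>M^{7\eta}$ values of $v$. For two of these, $v=\bar a/a$ and $v'=\bar{a'}/a'$, the points $vz$ and $v'z$ lie in the same disc. So $(v-v')z$ is within $1$ of $D_0\Z[i]$. Now $v-v'=c/(aa')$ with $c\in\Z[i]$ and $1\le|c|\le2M^{27\eta}$. Hence $z$ is within $M^{27\eta}$ of a point $D_0\rho$ with $\den(\rho)\le|c|^2\le4M^{54\eta}$.

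Put $Q_0=\lfloor M^{60\eta}\rfloor$, so that $|D_0|\ge Q_0^8$. Call $z$ \emph{major} if it is within $Q_0$ of a point $D_0\rho$ with $\den(\rho)\le Q_0$. If $z$ is not major, then the last paragraph shows that $|\widehat\mu(tz)|\le2\eps^2$ for all integers $1\le t\le\eps^{-2}$. By the Erd\H{o}s--Tur\'an inequality \cite[Chapter 1]{montgomery}, the left side of \eqref{frac} is then $\eps+O(\eps^2L)$. The support of $\mu$ has a common denominator of modulus at most $\exp(L^{O(1)})$. So Lemma \ref{sample}, with $r=2$, gives a set $\Theta_0$ of at most $\eps^{-1}L^{O(1)}$ rotations covering every point that is not major.

It remains to enlarge $D_0$, which we do as in \cite[Section 5.3]{manners}. Let $\theta=(1+2i)/(1-2i)$ and $T=\lceil2\log R\rceil$, and put
\[
\Theta=\bigcup_{j=0}^T\theta^j\Theta_0,\qquad D=(1-2i)^TD_0,\qquad Q=Q_0^2 .
\]
If $\Theta$ does not cover $z$, then each $\theta^jz$ is within $Q_0$ of a point $D_0\rho_j$ with $q_j=\den(\rho_j)\le Q_0$. The number $\theta\rho_j-\rho_{j+1}$ has denominator at most $5Q_0^2$ and modulus at most $2Q_0/|D_0|$, so it vanishes. Thus $\rho_T=\theta^T\rho_0$. Both $q_0q_T\rho_0$ and $\theta^Tq_0q_T\rho_0$ are therefore Gaussian integers, so $(1-2i)^T$ divides the former. Hence $D_0\rho_0=D\rho$ with $\den(\rho)\le q_0q_T\le Q$.
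\end{proof}

\section{Proof of the cyclotomic lemma}\label{sec-cyc}

Fix $S$, write $K,\cO,B$ for $K_S,\cO_S,B_S$, and put $d=|B|\le L^{O(1)}$. Let $\sigma$ range over the $d$ embeddings of $K$ that fix $i$. They commute with complex conjugation and identify $K\otimes\R$ with $\C^d$.

The basis dual to $B$ under the trace to $\Q(i)$ consists of the elements $\prod_{m\in S}(\zeta_m^{-a_m}-\zeta_m)/m$, whose conjugates have modulus at most $2^s/d$. This has two consequences. First, the coordinates of $x\in K$ in the basis $B$ have modulus at most $2^s\max_\sigma|\sigma(x)|$. Second, a $\Q(i)$-linear map $w:K\to\C$ with $|w|\le Q$ on $B$ has the form
\begin{equation}\label{arch}
w(x)=\sum_\sigma w_\sigma\sigma(x),\qquad|w_\sigma|\le2^sQ .
\end{equation}

\subsection{A model case}

We first pretend that a rotation can be chosen with perfectly uniform residue and perfectly uniform conjugates. Call $\tau:\cO\to\T$ \emph{admissible} if it is a homomorphism of order $q\le Q^d$, every prime factor of $q$ exceeds $2X$, and no prime is thin for $\tau$. Write
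\[
U(q)=\{u\in\cO/q\cO\,:\,u\bar u=1\}.
\]
The following is proved in Appendix \ref{app}.

\begin{proposition}\label{local}
Let $\tau$ be admissible of order $q$.
\begin{enumerate}[label=(\roman*)]
\item The homomorphism $a\mapsto a/\bar a$ maps $(\cO/q\cO)^\times$ onto $U(q)$.
\item If $u$ is uniform in $U(q)$, then $\tau(u)$ takes each value in $q^{-1}\Z/\Z$ with probability at least $1/(2q)$.
\end{enumerate}
\end{proposition}

\begin{cor}\label{model}
Let $\tau$ be admissible of order $q$, let $(w_\sigma)\in\C^d$, and let $(u,\omega)$ be uniform in the compact group $U(q)\times(S^1)^d$. Then
\begin{equation}\label{hit}
\Big\|\tau(u)+\Re\sum_\sigma w_\sigma\omega_\sigma\Big\|<\eps/4
\end{equation}
with probability at least $\eps/20$.
\end{cor}

\begin{proof}
Put $Y=\Re\sum_\sigma w_\sigma\omega_\sigma$. If $q\eps\ge4$, then for any $Y$ at least $q\eps/4$ elements of $q^{-1}\Z/\Z$ are acceptable values for $\tau(u)$. The probability is then at least $\eps/16$.

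Otherwise put $t=q\eps/4<1$. The probability is at least $\Prob(\|qY\|<t)/(2q)$. By rotation invariance, $qY$ is a mixture of variables $\varrho\cos\phi$ with $\varrho\ge0$ fixed and $\phi$ uniform. For $\varrho>0$ such a variable has density at least $1/(\pi\varrho)$ on $[-\varrho,\varrho]$, and the set $\{y:\|y\|<t\}$ has measure at least $2t\varrho$ in that interval. So $\Prob(\|qY\|<t)\ge2t/\pi$, and the probability is at least $\eps/(4\pi)$.
\end{proof}

\subsection{Rotations with a small common denominator}

To imitate the model we use subset products of a few random elements, following Erd\H{o}s and R\'enyi \cite{er}.

\begin{proof}[Proof of Lemma \ref{cyc}]
A \emph{test} consists of an admissible $\tau$, together with numbers $w'_\sigma\in\frac{\eps}{10d}\Z[i]$ of modulus at most $2^{s+1}Q$. There are at most $q^{2d}$ homomorphisms of order $q$, so the number $W\ge1$ of tests is at most $\exp(L^{O(1)})$. Let $T\le L^{O(1)}$ be the least integer with $2^T-1\ge400W/\eps$.

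For non-zero $a_1,\dots,a_T\in\cO$ and non-empty $I\subseteq\{1,\dots,T\}$, put $g_I=\prod_{j\in I}a_j/\bar{a_j}$. Consider a test in which $\tau$ has order $q$. We say that $(a_j)$ \emph{passes} it if all $a_j$ are non-zero and one of the following holds: either some $a_j$ is not invertible modulo $q$, or
\begin{equation}\label{pass}
\Big\|\tau(g_I\bmod q)+\Re\sum_\sigma w'_\sigma\sigma(g_I)\Big\|<\eps/3
\end{equation}
for a proportion at least $\eps/40$ of the sets $I$.

\begin{claim*}
Some $(a_j)$ with all $|\sigma(a_j)|\le\exp(L^{O(1)})$ passes every test.
\end{claim*}

\begin{proof}[Proof of claim]
Let $H=\exp(L^{C'})$, where $C'$ is a large absolute constant. Choose $\xi_1,\dots,\xi_T$ independently and uniformly in the polydisc of radius $H$ in $\C^d$. Let $a_j\in\cO$ be obtained from $\xi_j$ by rounding down its real coordinates in the basis $B\cup iB$. It suffices to show that a fixed test is failed with probability at most $1/(2W)$.

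Let $b_j\in\cO$ be further independent elements, with coordinates uniform in $\{0,\dots,q-1\}$. Then $a'_j=a_j+b_j$ is the rounding of $\xi_j+b_j$. As $|\sigma(b_j)|\le2dq$, the laws of $(a_j)$ and $(a'_j)$ differ by $O(Td^2q/H)$ in total variation. We may therefore study $(a_j')$ instead, and we write $g'_I$ for its subset products.

The residues $a'_j\bmod q$ are uniform, and independent of each other and of the $\xi_j$. Condition on their all being invertible. By Proposition \ref{local}(i), the pairs
\[
\Big(a'_j/\bar{a'_j}\bmod q,\ \big(\xi_{j,\sigma}/\bar{\xi_{j,\sigma}}\big)_\sigma\Big)
\]
are then independent and uniform in $U(q)\times(S^1)^d$. Their products $(u_I,\omega_I)$ over non-empty sets $I$ are uniform and pairwise independent. By Corollary \ref{model} and Chebyshev's inequality, a proportion at least $\eps/40$ of them satisfy \eqref{hit} with $w'$ in place of $w$, except with probability at most
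\[
\frac{80}{\eps(2^T-1)}\le\frac1{5W}.
\]

Outside an event of probability at most $Td/H$, all $|\xi_{j,\sigma}|$ are at least $\sqrt H$. In that case the $a'_j$ are non-zero and $\sigma(g'_I)=\omega_{I,\sigma}+O(Tdq/\sqrt H)$. If $C'$ is large enough, then \eqref{hit} implies \eqref{pass}, and the three error probabilities sum to at most $1/(2W)$.
\end{proof}

Fix such $a_j$, and put $n_S=\lceil2X\rceil!\,\prod_jN_{K/\Q}(a_j)\le\exp(L^{O(1)})$. Let $\mu$ be the law of $g_I$ for a uniformly random non-empty $I$. Each $n_Sg_I$ lies in $\cO$ and has coordinates of modulus at most $2^sn_S$. Lemma \ref{sample}, with $r=2d$, gives a set $\Theta_S$ of the required size which covers every $z$ satisfying \eqref{frac}.

Now let $z$ and $\lambda$ be as in the statement. By (ii), the order $q'$ of $\Re\lambda\pmod1$ on $n_S^{-1}\cO$ divides $q$. It is coprime to $n_S$, so it is also the order of $\tau$ on $\cO$. Thus $\tau$ is admissible, the $a_j$ are invertible modulo $q'$, and $\Re\lambda(g_I)\equiv\tau(g_I\bmod q')\pmod1$. By (i), the map $w(x)=xz-\lambda(x)$ has the form \eqref{arch}. Hence
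\[
\Re(g_Iz)\equiv\tau(g_I\bmod q')+\Re\sum_\sigma w_\sigma\sigma(g_I)\pmod1 .
\]
Apply \eqref{pass} to a test with this $\tau$ and with $|w'_\sigma-w_\sigma|\le\eps/(10d)$. Since $\eps/3+\eps/10<\eps/2$, we obtain \eqref{frac}.
\end{proof}

\section{Proof of the lower bound}\label{sec-lower}

\subsection{Introductory remarks}

Suppose that Theorem \ref{lower} fails for some small $c$ and $\eps$. Since $E_\theta=E_{-\theta}$, and since we may add rotations, there is a covering set $\Theta$ of size $n=\lceil c\,\eps^{-1}(\log L)^{1/7}\rceil$ with no two elements opposite. Put $K=\eps n$, which we may assume is large. Let $k$ be the least odd integer exceeding $12K$, and set
\[
\gamma=\frac1{32k^2},\qquad\Delta=n^{\gamma/30}.
\]
Then $k^7\ll c^7\log\log n$. In particular, factors such as $\log n$ and $k^{O(k)}$ are smaller than any fixed positive power of $n^\gamma$.

We need the following divisor bound. For fixed $r$ it is due to Chang \cite{chang2}. We prove the version stated here in Appendix \ref{app}.

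\begin{proposition}\label{divisor}
Let $A$ be large, let $1\le r\le\frac16\log\log A$, and let $\omega_1,\dots,\omega_r\in\C$. A circle centred at $0$ contains at most $\exp(O(r\log A/\log\log A))$ numbers of the form $\sum_jc_j\omega_j$ with integers $|c_j|\le A$.
\end{proposition}

We apply this only with $r\le k$ and $n\le A\le n^{O(k^4)}$. If $c$ is small enough, the bound is then at most $\Delta$. Likewise, by the classical divisor bound, a positive integer of size $n^{O(k^4)}$ has at most $\Delta$ divisors.

\subsection{Linear relations between rotations}

\begin{lemma}\label{paucity}
Let $1\le l\le k$ and $1\le h\le n^2$. At most $n^{l-1-\gamma}h$ tuples $(\theta_1,\dots,\theta_l)$ of distinct elements of $\Theta$ satisfy a relation $\sum_jt_j\theta_j=0$ with integers $1\le|t_j|\le h$.
\end{lemma}

Proposition \ref{divisor} alone gives the bound $n^{l-1}h\Delta$, which is just too weak. We improve it by showing that, for most tuples, $t_1,\dots,t_{l-1}$ are almost determined by $\theta_1,\dots,\theta_{l-1}$.

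\begin{proof}
There are no such tuples when $l\le2$, so let $l\ge3$. Given all the $t_j$ and $\theta_1,\dots,\theta_{l-2}$, we know the non-zero number $t_{l-1}\theta_{l-1}+t_l\theta_l$. This leaves at most two choices for $(\theta_{l-1},\theta_l)$, as distinct circles meet at most twice. So there are at most $2(2h)^ln^{l-2}$ tuples, which suffices when $h\le n^{1/(2k)}$. From now on assume $h>n^{1/(2k)}$, and fix one relation for each tuple.

We use a standard decomposition of graphs. Put $\varrho=32k^3$. In any graph with at most $n^2$ edges, there are vertex-disjoint induced subgraphs (``pieces'') of radius at most $\varrho$ that together contain a proportion at least $n^{-2/\varrho}$ of the edges. Indeed, let $e_j$ count the edges inside the ball of radius $j$ about a non-isolated vertex. Then $e_{j+1}\le n^{2/\varrho}e_j$ for some $1\le j\le\varrho$. Take that ball as a piece, delete it and the at most $e_{j+1}$ edges that meet it, and repeat.

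Now carry out the following for $i=1,\dots,l-1$ in turn. For each value of $(\theta_j)_{j\ne i,l}$, regard the surviving tuples with that value as the edges $(\theta_i,\theta_l)$ of a bipartite graph on two copies of $\Theta$. Decompose this graph, and discard the tuples that are not inside a piece. At the end, a proportion at least $n^{-2k/\varrho}=n^{-2\gamma}$ of the tuples survives.

\begin{claim*}
The vertices of each piece can be given positive integer labels $d(\cdot)\le n^{O(k^4)}$ such that $d(\theta_i)\mid t_i\,d(\theta_l)$ for every edge, and each label occurs at most $\Delta$ times on each side.
\end{claim*}

\begin{proof}[Proof of claim]
Let $\Psi:\Q^{l-1}\to\C$ be the linear map that sends $l-2$ of the standard basis vectors, denoted $\mathbf e_j$ for $j\ne i,l$, to the fixed $\theta_j$, and sends the last one to the centre of the piece. Solve the relations along a tree of shortest paths from the centre. This gives, for each vertex $\theta$, a vector $v(\theta)$ with $\Psi v(\theta)=\theta$. Its coordinates have a common denominator, and numerators, of size at most $(2h)^\varrho$.

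For each edge, the vector
\[
t_iv(\theta_i)+t_lv(\theta_l)+\sum_{j\ne i,l}t_j\mathbf e_j
\]
lies in $\ker\Psi$, and has entries of size $n^{O(\varrho)}$ once denominators are cleared. By Cramer's rule, the span of these vectors is the kernel of a surjection $\Phi:\Q^{l-1}\to\Q^r$ whose matrix has integer entries of size $n^{O(\varrho k)}$. We may write $\Psi=\Psi'\Phi$ with $\Psi'$ linear.

Let $d(\theta)$ be the least common denominator of $\Phi v(\theta)$. On each edge we have $t_i\Phi v(\theta_i)+t_l\Phi v(\theta_l)\in\Z^r$, which gives the divisibility. Also $d(\theta)\theta$ lies on the circle of radius $d(\theta)$, and is the image under $\Psi'$ of an integer vector of size $n^{O(k^4)}$. So Proposition \ref{divisor} bounds the multiplicity of each label.
\end{proof}

For a surviving tuple and $i<l$, use the labels from round $i$ to define
\[
t_i^*=\frac{d(\theta_i)}{\gcd(d(\theta_i),d(\theta_l))}.
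\]
This divides both $t_i$ and $d(\theta_i)$. Observe that the relevant piece is determined by $(\theta_j)_{j\ne i,l}$ together with \emph{either} $\theta_i$ or $\theta_l$.

First count the survivors with $t_i^*\le hn^{-4\gamma}$ for some $i$. Fix $i$ and all coordinates except $\theta_i$. Then $d(\theta_l)$ is known, and $d(\theta_i)$ is $t_i^*$ times one of its divisors. So there are at most $hn^{-4\gamma}\Delta^2$ choices for $\theta_i$, and at most $k\Delta^2n^{l-1-4\gamma}h$ such tuples.

For the other survivors, fix $\theta_1,\dots,\theta_{l-1}$. For each $i<l$ the label $d(\theta_i)$ is known, so $t_i^*$ has at most $\Delta$ possible values and $t_i$ has at most $2n^{4\gamma}\Delta$. The numbers $t_1,\dots,t_{l-1}$ then determine $t_l\theta_l$, and hence $\theta_l$. The number of these tuples is at most
\[
n^{l-1}(2n^{4\gamma}\Delta)^k\le n^{l-1+5/(32k)}\le n^{l-1-4\gamma}h .
\]
In all there are at most $n^{l-1-3\gamma}h$ survivors, and the lemma follows.
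\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\Gamma\le\T^\Theta$ be the closure of the set of points $(\Re(\theta z))_{\theta\in\Theta}$ with $z\in\C$. A character $t\in\Z^\Theta$ is trivial on $\Gamma$ exactly when $\sum t_\theta\theta=0$. Choose $x\in\Gamma$ by Haar measure, and put $\mathbf S=\{\theta:\|x_\theta\|\le\eps\}$. Since $\Theta$ covers $\C$, the set $\mathbf S$ is never empty. We show that it is empty with positive probability.

For $J\subseteq\Theta$, let $w_J(h)$ be the number of relations $\sum_{\theta\in J}t_\theta\theta=0$ of height $\max|t_\theta|\le h$, including the zero relation. By Lemma \ref{paucity}, for $j\le k$ and $1\le h\le n^2$,
\begin{equation}\label{few}
\#\{J\,:\,|J|=j,\ w_J(h)>1\}\le kn^{j-1-\gamma}h .
\end{equation}
Put $m=\lfloor n^{\gamma/2}\rfloor$ and $H=6mn$, and call $J$ \emph{free} if $w_J(2H)=1$.

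For every positive integer $h$ there are Selberg polynomials $\phi^-\le1_{[-\eps,\eps]}\le\phi^+$ on $\T$, of degree at most $h$ and with integrals $2\eps\pm1/(h+1)$; see \cite[Chapter 1]{montgomery}. When $h=n$, the Fourier coefficients of $\phi^+\ge0$ have modulus at most $3\eps$. So for every $J$,
\begin{equation}\label{crude}
\Prob(J\subseteq\mathbf S)\le(3\eps)^{|J|}w_J(n).
\end{equation}
Next take $h=H$. The indicator of $J\subseteq\mathbf S$ is at most $\prod_{\theta\in J}\phi^+(x_\theta)$, and falls short of it by at most $\sum_{\theta\in J}(\phi^+-\phi^-)(x_\theta)\prod_{\theta'\in J\setminus\{\theta\}}\phi^+(x_{\theta'})$. For free $J$ only constant terms contribute to the expectations. Hence, if $J$ is free and $|J|\le k$,
\begin{equation}\label{indep}
\Prob(J\subseteq\mathbf S)=(2\eps)^{|J|}\big(1+O(k/m)\big).
\end{equation}

Let $Z_j$ be the number of free $j$-element subsets of $\mathbf S$. Call a pair $(I,\theta)$ \emph{critical} if $I$ is free, $|I|<k$, and $J=I\cup\{\theta\}$ is not free. Let $Z'$ be the number of critical pairs with $J\subseteq\mathbf S$. We have the Bonferroni-type inequality
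\begin{equation}\label{bonf}
1_{\mathbf S=\emptyset}\ge\sum_{j=0}^k(-1)^jZ_j-Z' .
\end{equation}
This is clear if $\mathbf S$ is empty. Otherwise fix $\theta\in\mathbf S$, and cancel each free $I\not\ni\theta$ against $I\cup\{\theta\}$ where possible. A set $I$ that is left over either has the odd size $k$, or forms a critical pair with $\theta$.

By \eqref{few} and \eqref{indep}, for $j\le k$,
\begin{equation}\label{poisson}
\E Z_j=\frac{(2K)^j}{j!}+O\big((2K)^kn^{-\gamma/4}\big).
\end{equation}
To bound $\E Z'$, we sum $w_J(n)$ over critical pairs with $|J|=j$. We split according to the dimension of the span of the relations on $J$ of height at most $n$. Each $J$ comes from at most $k$ pairs.

\emph{Dimension zero.} Here $w_J(n)=1$. As $J$ is not free, \eqref{few} bounds the contribution by $12k^2n^{j-\gamma/2}$.

\emph{Dimension one.} If the primitive relation has height in $(h/2,h]$, with $h\le2n$ a power of two, then $w_J(n)\le6n/h$. By \eqref{few} the contribution is $O(k^2n^{j-\gamma}\log n)$.

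\emph{Dimension at least two.} Project the relations of height at most $n$ onto two coordinates in which they have rank two. Choose two of these relations, $b_1$ and $b_2$, whose projections have the largest determinant. All the projections then have coordinates in $[-1,1]^2$ with respect to those of $b_1,b_2$. So the translates of our set of relations by $3u_1b_1+3u_2b_2$, for integers $0\le u_1,u_2<m$, are disjoint. This shows that $w_J(H)\ge m^2w_J(n)$.

Since $I$ is free, a relation of height at most $H$ is determined by the coefficient of $\theta$. So $w_J(H)$ is at most three times the number of $1\le t\le H$ for which $t\theta$ is a combination of $I$ with integer coefficients of size at most $H$. For fixed $I$ and $t$, Proposition \ref{divisor} allows at most $\Delta$ such $\theta$. The contribution is thus at most $3n^{j-1}H\Delta/m^2=18n^j\Delta/m$.

The three contributions total at most $n^{j-\gamma/4}$. By \eqref{crude}, $\E Z'\le k(3K)^kn^{-\gamma/4}$. Combining this with \eqref{bonf} and \eqref{poisson} gives
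\[
\Prob(\mathbf S=\emptyset)\ge e^{-2K}-\frac{(2K)^{k+1}}{(k+1)!}-O\big(k(3K)^kn^{-\gamma/4}\big).
\]
The second term is at most $(e/6)^{12K}\le e^{-9K}$ in size, and the third is $o(e^{-2K})$. So the probability is positive, which is the desired contradiction.
\end{proof}

\appendix

\section{Proofs of auxiliary results}\label{app}

\subsection{The unit circle modulo $q$}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\cO^+=\cO\cap\R$. We have $2\cO\subseteq\cO^+[i]$, and the primes dividing $q$ are odd and unramified in $K$. So $\cO/q\cO$ is a product of rings $A[i]=A\oplus Ai$, where $A=\cO^+/\fp^e$ for a prime $\fp$ of $\cO^+$. The rational prime $p$ below $\fp$ generates the maximal ideal of $A$. Correspondingly, $U(q)$ is the product of the circles
\[
U(A)=\{a+bi\,:\,a,b\in A,\ a^2+b^2=1\}.
\]

For (i), let $u\in U(A)$. Both $x=1+u$ and $x=i(1-u)$ satisfy $x=u\bar x$. Their norms $x\bar x$ sum to $4$, so one of them is invertible.

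For (ii), write $N=N\fp$. The circle modulo $\fp$ has $N\pm1$ points. By Hensel's lemma, each point modulo $\fp^j$ has $N$ lifts modulo $\fp^{j+1}$. Take $A=\cO^+/\fp^j$, and let $\chi$ be a complex additive character of $A[i]$ that is non-trivial on $p^{j-1}A[i]$. We claim that
\begin{equation}\label{kloost}
\big|\E_{u\in U(A)}\chi(u)\big|\le3N^{-j/3}\le N^{-j/4}.
\end{equation}
The second inequality holds because $N>2X$ is large. For the first, write $\chi(a+bi)=\psi(\alpha a+\beta b)$, where $\psi$ is a character of $A$ non-trivial on $p^{j-1}A$, and one of $\alpha,\beta$ is a unit.

If $j=1$, detect $a^2+b^2=1$ with additive characters and evaluate the two Gauss sums. This gives
\[
\sum_{u\in U(A)}\chi(u)=\pm\sum_{t\in A^\times}\psi\Big(-t-\frac{\alpha^2+\beta^2}{4t}\Big),
\]
which has modulus at most $2\sqrt N$ by Weil's bound for Kloosterman sums \cite{weil}.

If $j\ge2$, put $l=\lfloor j/2\rfloor$. For $h\in A$, multiplication by $1+ip^{j-l}h$ permutes $U(A)$, and multiplies $\chi(a+bi)$ by $\psi(p^{j-l}h(\beta a-\alpha b))$. After averaging over $h$, only the points with $\beta a\equiv\alpha b\pmod{\fp^l}$ contribute. There are at most two such points on the circle modulo $\fp^l$. So the average has modulus at most $2/((N-1)N^{l-1})\le3N^{-j/3}$. This proves \eqref{kloost}.

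Now suppose that $t\tau$ has order $q'>1$, and that $p^j$ exactly divides $q'$, with $j\ge1$. Then $(q'/p)t\tau$ has order $p$, and so is a character of $\cO/p\cO=\prod_{\fp\mid p}\cO/\fp\cO$. Let $\Sigma$ be the set of $\fp$ on whose factor it is non-trivial. It vanishes on an ideal of index $\prod_{\fp\in\Sigma}(N\fp)^2$. As $p$ is not thin, $\prod_{\fp\in\Sigma}N\fp>p^{12}$.

For $\fp\in\Sigma$, the $\fp$-component of $t\tau$ has order exactly $p^j$, so \eqref{kloost} applies to it. Multiplying over $\fp$ and $p$ gives
\[
\big|\E_{u\in U(q)}e(t\tau(u))\big|\le(q')^{-3}.
\]
At most $q'$ residues $t$ modulo $q$ give order $q'$, and $\sum_{q'>2X}(q')^{-2}<1/2$. Fourier inversion on $q^{-1}\Z/\Z$ now gives (ii).
\end{proof}

\subsection{The divisor bound}

\begin{proof}[Proof of Proposition \ref{divisor}]
Choose one coefficient vector for each of the numbers being counted. This gives a set $V\subseteq\Z^r\cap[-A,A]^r$, which we may assume is non-empty. The map $\lambda(v)=\sum_jv_j\omega_j$ is injective on $V$. A suitable multiple $\lambda'$ of $\bar\lambda$ satisfies $\lambda\lambda'=1$ on $V$. Put $y=(\log A)^{1/4}$ and $B=(rA)^r$.

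Let $\Lambda$ be the lattice generated by $V$. Call a subgroup of $\Lambda$ \emph{small} if its index exceeds $y$ or is infinite. As long as $V$ lies in a union of two small subgroups, replace $V$ by the larger of its intersections with them, and update $\Lambda$.

By Hadamard's inequality, the quantity $(rA)^{\operatorname{rank}\Lambda}/\operatorname{covol}(\Lambda)$ lies in $[1,B]$. It never increases, since the new lattice can be extended to a subgroup of finite index in the old one by adjoining one vector of the old $V$ for each lost dimension. At each step either the rank falls, or this quantity falls by a factor of at least $y$. So the process stops after at most
\[
r+\log B/\log y=O(r\log A/\log\log A)
\]
steps, each of which at worst halves $|V|$. It therefore suffices to prove that $|V|\le\exp(O(y^2\log\log A))$ when
\begin{equation}\label{irred}
V\text{ is not contained in a union of two small subgroups of }\Lambda .
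\end{equation}
We rescale so that $\lambda(v_0)=\lambda'(v_0)=1$ for some $v_0\in V$.

\begin{claim*}
Let $F$ be a field with a non-Archimedean absolute value whose residue characteristic is zero or exceeds $y$. If $\mu,\mu':\Lambda\to F$ are additive and $\mu\mu'=1$ on $V$, then $|\mu|$ is constant on $V$.
\end{claim*}

\begin{proof}[Proof of claim]
Let $a$ and $a'$ be the maxima of $|\mu|$ and $|\mu'|$ on $V$. If $|\mu|$ is not constant then $aa'>1$. So $V$ lies in the union of the proper subgroups $\{|\mu|<a\}$ and $\{|\mu'|<a'\}$ of $\Lambda$. The quotient by either subgroup embeds in the additive group of the residue field. Both are therefore small, contrary to \eqref{irred}.
\end{proof}

Consider the variety of pairs of additive maps $\mu,\mu':\Lambda\to\C$ with $\mu(v_0)=1$ and $\mu\mu'=1$ on $V$. If it contained a curve, some $\mu(v)$ with $v\in V$ would be non-constant on that curve, and so would have a pole at some place of its function field. This contradicts the claim, so the variety is finite. It is defined over $\Q$ by equations of degree at most two in at most $2r$ variables. By B\'ezout's inequality it has at most $4^r\le y$ points. Hence $\lambda$ and $\lambda'$ map $\Lambda$ into a number field $F$ of degree $d\le y$. By the claim again, each $\lambda(v)$ with $v\in V$ is a unit at all places above primes $p>y$.

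Take one of the at most $d(y+1)$ remaining places, normalized to extend a standard absolute value on $\Q$. Let $a,a'\ge1$ be the maxima of $|\lambda|$ and $|\lambda'|$ on $V$. If some vectors of $V$ form a basis of $\Lambda\otimes\Q$, then by Cramer's rule any $v\in V$ has coordinates in that basis that are ratios of integers of size at most $B$. These coordinates have absolute value at most $B$ at our place, so some basis vector has $|\lambda|\ge a/(rB)$.

Thus the $v\in V$ with $|\lambda(v)|<a/(rB)$ generate a subgroup of infinite index, and likewise for $\lambda'$. By \eqref{irred} some $v\in V$ lies in neither subgroup, whence $aa'\le(rB)^2$. It follows that $\log|\lambda(v)|=O(r\log A)$ for all $v\in V$.

Classify $v\in V$ by the valuations of $\lambda(v)$ at the remaining finite places, and by $\lfloor\log_2|\lambda(v)|\rfloor$ at the infinite ones. The ramification indices are at most $d$, so the number of classes is at most
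\[
O(dr\log A)^{d(y+1)}=\exp(O(y^2\log\log A)).
\]
If $v$ and $v'$ are in the same class, then $\lambda(v)/\lambda(v')$ is an algebraic integer in $F$ whose conjugates have modulus at most $2$. The coefficients of its characteristic polynomial are at most $4^d$ in size. So each class has at most $d(2\cdot4^d+1)^d=\exp(O(y^2))$ elements, which completes the proof.
\end{proof}

\end{document}
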